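\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb, stmaryrd, fullpage}

\newtheorem{theorem}{Theorem}[subsection]
\numberwithin{equation}{theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{notation}[theorem]{Notation}

\def\FF{\mathbb{F}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\be{\mathbf{e}}
\def\bv{\mathbf{v}}
\def\bp{\mathbf{p}}
\def\bz{\mathbf{z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\gothm}{\mathfrak{m}}
\newcommand{\gotho}{\mathfrak{o}}
\newcommand{\del}{\partial}
\newcommand{\tF}{\tilde{F}}
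\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\rsw}{rsw}
\DeclareMathOperator{\Tay}{Tay}
\newcommand{\ins}{\mathrm{ins}}
\newcommand{\sep}{\mathrm{sep}}

\begin{document}

\title{Fields of definition of refined Swan conductors:\\
a Hasse-Arf theorem in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $K$ be a complete discretely valued field whose residue field, possibly
imperfect, has characteristic $p>0$ and a finite $p$-basis. We prove that the
multiplicity of a refined Swan conductor in a Galois representation of $K$ is
divisible by the inseparable degree of its field of definition times the index
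of an explicit Brauer class. This strengthens the Hasse-Arf theorem, and it
holds in mixed characteristic for every prime and every ramification break.
Examples show that the bound is attained. The proof converts the Galois action
on a Frobenius antecedent into a connection in characteristic $p$, whose
$p$-curvature is computed by the refined Swan conductor.
\end{abstract}

\section*{Introduction}

Let $K$ be a complete discretely valued field with uniformizer $t$ and residue
field $k$ of characteristic $p>0$. For $K$ of equal characteristic, Kedlaya
\cite{kedlaya} used $p$-adic differential modules to define Swan conductors of
representations of $G_K$. He proved that they are integers, and that the graded
pieces $G_K^b/G_K^{b+}$ of the resulting filtration are abelian and killed by
$p$. Xiao identified this filtration with the logarithmic one of Abbes-Saito
\cite{xiao1}, and proved integrality in mixed characteristic for $p>2$
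\cite{xiao2}. Saito proved integrality of the nonlogarithmic conductor in
general \cite{saito-graded}. He also described each character of
$G_K^b/G_K^{b+}$ by a differential form
\[
\omega = \omega_1 \dlog x_1 + \cdots + \omega_n \dlog x_n,
\]
its refined Swan conductor \cite{saito-wild, saito3}. Here $x_1,\dots,x_n$ is a
$p$-basis of the fraction field $\kappa = k(t)$ of the graded ring of $K$, and
the $\omega_i$ lie in $\overline{k}\, t^{-b}$.

Integrality of the Swan conductor is a statement about the denominator of $b$.
That denominator is only one factor of the degree of the \emph{field of
definition} $\kappa(\omega) = \kappa(\omega_1,\dots,\omega_n)$ over $\kappa$.
Our main result (Theorem~\ref{T:main}) is that in either characteristic, the
multiplicity of $\omega$ in any representation of $G_K$ with finite image is
divisible by
\[
[\kappa(\omega):\kappa]_{\ins} \cdot
\ind \Bigl( \bigotimes_{i=1}^n\, [f_b\, \omega_i, x_i)_{\kappa(\omega)} \Bigr).
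\]
The first factor is the inseparable degree. The second is the index of a product
of cyclic algebras, in which $f_b \in \kappa$ is an explicit scalar, equal to $1$
when $b < p\,v(p)/(p-1)$. It measures, among other things, the failure of
$\omega$ to be closed. We assume that $k$ has a finite $p$-basis, but the first
factor and an explicit divisor of the second persist for arbitrary $k$
(Corollary~\ref{C:rank}). The multiplicity can equal the displayed product,
with the two factors any prescribed powers of $p$ and with $b/v(p)$ arbitrarily
large (Example~\ref{E:sharp}).

For representations of rank one, the equality $\kappa(\omega) = \kappa$ follows
from work of Kato and Kato-Saito \cite{kato, kato-saito}. In higher rank, Kato
\cite{kato-diff} and Hu \cite{hu} proved that the \emph{product} of the refined
conductors is rational, for certain extensions with monogenic rings of integers.
Such a statement bounds the exponent of $\kappa(\omega)/\kappa$, and not its
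degree. For varieties in characteristic $p$, Beilinson's theorem that
characteristic cycles are integral \cite{saito-cc} constrains the field of
definition of the line spanned by the nonlogarithmic analogue of $\omega$. The
equal characteristic case of our theorem follows quickly from Xiao's theory of
refined radii \cite{xiao-refined} and the Azumaya property of differential
operators \cite{bmr}. The substance of this paper is the mixed characteristic
case, for which a differential approach was requested in \cite[\S 3.7]{kedlaya}.

Two obstacles arise there. To form a differential module over $K$ itself, one
must adjoin the character values of the representation, and this enlarges
$\kappa$ inseparably. If one passes instead to a field of norms, a conductor of
large break is replaced by a $p^j$-th power, and the field of definition is
again lost. We take the second route and recover the $p^j$-th root. The Galois
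group of $K$ still acts, through $q$-difference operators, on the differential
module of the field of norms after an extension of scalars. At one particular
radius, these operators reduce to a connection in characteristic $p$. The use of
such operators is familiar from $(\phi,\tau)$-modules \cite{caruso} and integral
$p$-adic Hodge theory \cite{bms}. The rationality of the connection rests on a
sharp Ax-Sen-Tate estimate, modelled on that of Le Borgne \cite{leborgne}. Our
comparison of filtrations by tilting is in the spirit of Hattori \cite{hattori}.

We do not determine the exact set of multiplicities of a given $\omega$. For
large breaks there are further obstructions, as we explain in
Subsection~\ref{S:converse}.

\section{Refined Swan conductors}

This section fixes notation and states the results that we take from the
literature.

\subsection{Leading terms and forms}

\begin{hypothesis}
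Let $K$ be a complete discretely valued field whose residue field $k$ has
characteristic $p>0$. Except in Corollary~\ref{C:rank}, assume that $k$ has a
finite $p$-basis. Let $x_1,\dots,x_{n-1} \in \gotho_K$ lift a $p$-basis, and let
$x_n = t$ be a uniformizer. Let $C$ be a completed algebraic closure of $K$, with
valuation $v$ normalized by $v(t)=1$. In mixed characteristic, put $e = v(p)$ and
$e_0 = e/(p-1)$.
\end{hypothesis}

\begin{defn}
Let $\gr K = k[t^{\pm 1}]$ and $\gr C = \overline{k}[t^{\QQ}]$ be the graded rings
for $v$, and let $\ini(a)$ denote the leading term of $a$. We abbreviate
$\ini(x_i)$ to $x_i$; these elements form a $p$-basis of $\kappa = \Frac \gr K$.
A \emph{form of level $b$} is an element
\[
\omega = \sum_i \omega_i \dlog x_i \in \Omega^1_\kappa \otimes_\kappa \Frac \gr C
\]
with each $\omega_i \in \gr C$ homogeneous of degree $-b$. Its \emph{field of
definition} is $\kappa(\omega) = \kappa(\omega_1,\dots,\omega_n)$. Let
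$\alpha_\omega \in \Omega^1_{\kappa(\omega)}$ be given by the same sum; it may
vanish even if $\omega$ does not. Neither $\kappa(\omega)$ nor $\alpha_\omega$
depends on the choice of the $x_i$.
\end{defn}

\begin{defn} \label{D:weights}
Let $b>0$ be rational. In mixed characteristic, put $\bp = \ini(p)$ and
\[
s(b) = \max_{m \in \ZZ_{\geq 0}} \{p^m (b - me)\}.
\]
Let $I(b)$ be the set of $m$ attaining the maximum, and put
\[
f_b = \sum_{m \in I(b)} \bp^m, \qquad j = \min I(b), \qquad l = \max I(b).
\]
Thus $j$ is the least nonnegative integer with $b \leq (j+1)e + e_0$. If equality
holds, we call $b$ \emph{critical}, and $l = j+1$; otherwise $l=j$. The inverse
of the function $s(\cdot)$ is $r(s) = \min_m \{me + s/p^m\}$. In equal
characteristic, put $j=l=0$ and $f_b = \bp^j = 1$.
\end{defn}

\subsection{The ramification filtration}

We write $G_K^b$ for the logarithmic filtration of Abbes-Saito.

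\begin{defn} \label{D:thickening}
In equal characteristic, put $P = \gotho_K$ and $J=0$. In mixed characteristic,
let $C_k \subseteq \gotho_K$ be the Cohen ring containing $x_1,\dots,x_{n-1}$, put
$P = C_k \llbracket T \rrbracket$, and write $\gotho_K = P/(J)$ with $T \mapsto t$
and $J$ an Eisenstein polynomial. We view the $x_i$ in $P$, with $x_n = T$.

Let $B$ be a $t$-adically complete $\gotho_C$-algebra. Consider a continuous
homomorphism $P \to B$ which agrees with the structure map modulo an element of
positive valuation. It is determined by the images $x_i(1+\delta_i)$ of the
$x_i$, and is given by the Taylor series
\[
\Tay_\delta(f) = \sum_I \frac{x^I \del^I f}{I!}\, \delta^I,
\qquad \del_i = \frac{\del}{\del x_i}.
\]
In mixed characteristic, $J \equiv T^e \pmod p$, so
\begin{equation} \label{eq:error}
v(\Tay_\delta(J)) \geq e + \min_i \{v(\delta_i)\}.
\end{equation}

Let $L/K$ be finite Galois with group $G$. Form $Q$ from $L$ as $P$ was formed
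from $K$. Lift $\gotho_K \to \gotho_L$ to a map $P \to Q$ taking $x_n$ to a unit
times a power of the variable of $Q$. Then $Q$ is finite free over $P$, and
$Q/JQ = \gotho_L$. For $r>0$ rational, let $D_r$ be the polydisc
$v(\delta_i) \geq r$ over $C$, and let $Y_r \to D_r$ be the pullback of $Q$ along
$\Tay_\delta$. The fibre of $Y_r$ over $0$ is identified with $G$.
\end{defn}

\begin{theorem}[Abbes-Saito, Saito] \label{T:AS}
Let $G^r$ denote the image of $G_K^r$ in $G$.
\begin{enumerate}
\item[(a)] The subgroup $G^r$ consists of the points of $G$ in the connected
component of $1$ in $Y_r$. If $G^r = 1$, then $Y_r$ is a disjoint union of copies
of $D_r$.
\item[(b)] There is an injective $G_K$-equivariant homomorphism $\rsw$ from the
characters $G_K^b/G_K^{b+} \to \FF_p$ to the forms of level $b$. The filtration
and $\rsw$ are functorial for extensions of complete discretely valued fields,
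and are unchanged by tame extensions, apart from the rescaling of $v$.
\item[(c)] Suppose $G^{b+} = 1$. The reduction of $Y_b$ is then finite \'etale
over the reduction $\mathbb{A}^n_{\overline{k}}$ of $D_b$, with fibre $G$ over
$0$. The fundamental group of $\mathbb{A}^n_{\overline{k}}$ acts on this fibre by
translations, through a surjection onto $G^b$. A character $\chi$ of $G^b$ with
$\rsw(\chi) = \omega$ pulls back to the Artin-Schreier character of
$\sum_i \omega_i \delta_i$.
\end{enumerate}
\end{theorem}
\begin{proof}
See \cite{as1}, \cite[\S\S 4--5]{as2}, and \cite{saito-wild, saito3}; part (c) is
the construction of $\rsw$. For general residue fields, see
\cite[\S 4]{kato-saito} and \cite[\S 3]{ooe}.
\end{proof}

\subsection{Connections in characteristic $p$}

\begin{defn} \label{D:brauer}
For $Z$ a field of characteristic $p$, $a \in Z$, and $x \in Z^*$, let $[a,x)$ be
the central simple $Z$-algebra of degree $p$ with generators $X,Y$ and relations
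\[
X^p = x, \qquad Y^p - Y = a, \qquad YX = X(Y+1).
\]
The rule $a \dlog x \mapsto [a,x)$ defines a homomorphism $\Omega^1_Z \to \Br(Z)$.
Its kernel consists of the forms $\beta - \calC(\beta)$, where $\beta$ is closed
and $\calC$ is the Cartier operator \cite[\S 9.2]{gs}. We write $\ind(\alpha)$ for
the index of the image of $\alpha \in \Omega^1_Z$; it is a power of $p$.
\end{defn}

\begin{defn}
A \emph{connection} over $\kappa$ is a finite dimensional $\kappa$-vector space
$N$ with commuting operators $\nabla_1,\dots,\nabla_n$ satisfying the Leibniz rule
for $x_1\del_1,\dots,x_n\del_n$. The $p$-curvatures $\Psi_i = \nabla_i^p - \nabla_i$
are $\kappa$-linear. We call $(a_1,\dots,a_n) \in \overline{\kappa}^n$ a
\emph{root} of $N$ if $(a_1^p,\dots,a_n^p)$ is a joint eigenvalue of the $\Psi_i$.
\end{defn}

The following is a form of the Azumaya property \cite[Theorem~2.2.3]{bmr}.

\begin{lemma} \label{L:azumaya}
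Fix $a \in \overline{\kappa}^n$, and put $Z = \kappa(a_1,\dots,a_n)$ and
$\alpha = \sum_i a_i \dlog x_i \in \Omega^1_Z$. Suppose that every root of a
connection $N$ has the form $(a_i + c_i^p - c_i)_i$ with $c_i \in \kappa$. Then
$[Z:\kappa] \ind(\alpha)$ divides $\dim_\kappa N$.
\end{lemma}
\begin{proof}
We may assume that $N$ is simple. We may also assume that $a$ is a root, since
adding $c_i^p - c_i$ changes neither $Z$ nor the Brauer class. The commutative
algebra $\kappa^p[\Psi_1,\dots,\Psi_n]$ acts by endomorphisms of $N$, hence through
a field, which we identify with $Z^p$. The operators $x_i, \nabla_i$ then make $N$
a module over the $Z^p$-algebra $\bigotimes_i [a_i^p, x_i^p)$. This algebra has
degree $p^n$ and index $\ind(\alpha)$, so $p^n \ind(\alpha)$ divides
$\dim_{Z^p} N$. Finally,
$[Z:\kappa] \dim_{Z^p} N = \dim_{\kappa^p} N = p^n \dim_\kappa N$.
\end{proof}

\subsection{Frobenius antecedents}

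\begin{defn} \label{D:antecedent}
Put $E = k((t))$. Let $V$ be a representation of $G_E$ with finite image on a
finite free module over $\calO = \ZZ_p[\zeta_{p^m}]$, and put
$\pi = \zeta_p - 1 \in \calO$. Let $\Gamma^\dagger$ be the overconvergent Cohen
ring of $E$ with coefficients in $\calO$, and let $D^\dagger(V)$ be the associated
$\nabla$-module \cite[\S 3.3]{kedlaya}.

Fix $s>0$ in $\ZZ[1/p]$. For $h$ a large integer, define $\rho \in (0,1)$ by
\[
\rho^{p^h s} = |\pi|.
\]
Note that $\rho \to 1$ as $h \to \infty$. After adjoining a root of
$\zeta_{p^m}-1$, we may assume that $\calO$ contains an element $\gamma$ such that
$\gamma^{p^h s}/\pi$ is a $1$-unit. The residue field of $\calO$ is still $\FF_p$;
let $\varpi$ be a uniformizer.

Let $F_\rho$ be the completion of
$\Frac(C_k\llbracket T \rrbracket \otimes_{\ZZ_p} \calO)$ for the $\rho$-Gauss
norm, and identify its residue field with $\kappa$ via $T/\gamma \mapsto t$. Let
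$M_\rho$ be the differential module over $F_\rho$ defined by $D^\dagger(V)$. Let
$F \subset F_\rho$ be the subfield obtained by $h$-fold Frobenius descent in all
variables \cite[\S 2.3]{kedlaya}. It has residue field $\kappa^{p^h}$ and
coordinates $X_i = x_i^{p^h}$. Put $d_i = X_i\, \del/\del X_i$.
\end{defn}

\begin{theorem}[Xiao] \label{T:xiao}
Suppose that $G_E^{s+}$ acts trivially on $V$. For $h$ sufficiently large, the
following hold.
\begin{enumerate}
\item[(a)] The Taylor series of every element of $M_\rho$ converges for
$|\delta_i| < \rho^s$. There is an $h$-fold Frobenius antecedent
$M \subset M_\rho$ over $F$, and it contains an $\gotho_F$-lattice $M^\circ$ stable
under the $d_i$.
\item[(b)] Suppose that $G_E^s$ acts by a scalar character with refined Swan
conductor $\omega$, possibly zero. Then the only eigenvalue of $d_i^p - d_i$ on
$M^\circ/\varpi M^\circ$ is $\omega_i^{p^{h+1}}$.
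\end{enumerate}
\end{theorem}
\begin{proof}
The convergence is the comparison theorem \cite[Theorem~4.4.1]{xiao1}. By
\cite[Proposition~2.3.2]{kedlaya}, the antecedent exists and has scale at most
$|\pi|^{-1}$. By \cite[Proposition~1.1.9]{kedlaya}, a cyclic vector for one of the
derivations then spans a lattice stable under that derivation. So each $d_i$ is
power-bounded, and as the $d_i$ commute, they preserve a common lattice.

At scale $|\pi|^{-1}$, Xiao's refined radii are the $p$-th roots of the eigenvalues
of the $p$-curvature. In logarithmic coordinates, passage to an antecedent takes a
refined radius $\pi\theta$ to $\pi\theta^p$ \cite[\S\S 1.3--1.4]{xiao-refined}.
Thus (b) is the statement that the refined radii of $M_\rho$ are $\pi\omega_i$ for
$\rho$ near $1$, which is the comparison with Saito's conductor
\cite[\S\S 2.3, 3.4]{xiao-refined}. Any sign is absorbed into the identification
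of $\FF_p$ with $\mu_p(\calO)$.
\end{proof}

\section{Passage to a field of norms}

\subsection{The Kummer tower}

\begin{hypothesis} \label{H:mixed}
In this section and the next, assume that $K$ has mixed characteristic, that $K$
contains a primitive $p$-th root of unity, and that $e>1$.
\end{hypothesis}

\begin{defn}
We use the tilting correspondence of \cite{scholze}, and identify $\gr C^\flat$
with $\gr C$ by $a \mapsto a^\sharp$. Choose systems $x_i^\flat \in C^\flat$ of
$p$-power roots of the $x_i$, and let $K_\infty$ be the extension of $K$ which
they generate. Then $\gotho_{K_\infty}/p$ is the quotient of the perfection of
$k\llbracket T \rrbracket$ by $T^e$. Hence the completion of $K_\infty$ is
perfectoid, and its tilt $K_\infty^\flat$ is the completed perfection of
$E = k((t))$, with $x_i$ corresponding to $x_i^\flat$. In particular,
$G_{K_\infty} = G_E$ and $\gr E = \gr K$.

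Let $\iota: P \to W(\gotho_{K_\infty^\flat})$ be the lift of $P \to \gotho_E$ with
$\iota(x_i) = [x_i^\flat]$. Then $\iota(J)$ generates the kernel of Fontaine's map
$\theta$, for $K_\infty$ and for its algebraic extensions.

Let $\epsilon \in C^\flat$ be a generator of $\ZZ_p(1)$, and define the Kummer
cocycle $c: G_K \to \ZZ_p^n$ by
$\sigma(x_i^\flat) = \epsilon^{c_i(\sigma)} x_i^\flat$. Put
$\bz = \ini(\epsilon^{1/p} - 1)$. This is the leading term of $\zeta - 1$ for a
primitive $p$-th root of unity $\zeta \in K$. So $\bz$ lies in $\gr K$, has degree
$e_0$, and satisfies $\bz^{p-1} = -\bp$.
\end{defn}

\begin{lemma} \label{L:tau}
After multiplying one of the $x_i$ by a $1$-unit if necessary, there exist
$\tau_1,\dots,\tau_n \in G_K$ fixing $\epsilon$ such that
$c(\tau_1),\dots,c(\tau_n)$ is the standard basis of $\ZZ_p^n$.
\end{lemma}
\begin{proof}
Let $N \subset K^*/K^{*p}$ be the group of classes which become trivial in
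$K(\mu_{p^\infty})$. By Kummer theory, it suffices that $N$ contain no monomial
$x^m$ with $0 \neq m \in \{0,\dots,p-1\}^n$. The leading terms of these monomials
are distinct and nontrivial modulo $p$-th powers. If $\mu_{2p} \subset K$, then $N$
is generated by a $p$-power root of unity, whose leading term is $1$, and we are
done. Otherwise $p=2$, and $N$ has order at most $4$ and contains $-1$. So at most
one monomial $x^m$ has its leading term in the image of $N$. If that monomial lies
in $N$, multiply some $x_i$ with $m_i=1$ by a $1$-unit whose class is not $\pm 1$.
This is possible because the $1$-units represent at least four square classes.
\end{proof}

We fix such choices. The $\tau_i$ commute modulo the normal subgroup fixing
$K_\infty(\mu_{p^\infty})$. Modulo that subgroup, every $\sigma \in G_K$ has the
form $\tau^{c(\sigma)} g$ with $g \in G_E$.

\subsection{Comparison of filtrations}

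\begin{prop} \label{P:compare}
Let $L/K$ be finite Galois with group $G$, and suppose $G^{b+} = 1$. Let
$H = \Gal(E'/E)$ be the image of $G_E$ in $G$, with its filtration as a quotient
of $G_E$. Put $s = s(b)$.
\begin{enumerate}
\item[(a)] We have $H^{s+} = 1$ and $H^s \subseteq G^b$.
\item[(b)] If a character of $G^b$ has refined Swan conductor $\omega$, then its
restriction to $H^s$ has refined Swan conductor $\omega^\flat$, where
\[
\omega^\flat_i = \sum_{m \in I(b)} (\bp^m \omega_i)^{p^m}.
\]
\item[(c)] Suppose that $\sigma \in G_K$ and that each
$\delta_i = \epsilon^{c_i(\sigma)}-1$ has valuation greater than $s$. Then for some
$g \in G_E$, the element $\sigma g^{-1}$ acts trivially on $L$, and acts on $E'$ by
the Taylor series at $\delta$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $L_\infty = LK_\infty$. By formal smoothness, we may lift the map
$Q \to \gotho_L$ through $\theta$ to a map $\phi: Q \to W(\gotho_{L_\infty^\flat})$.
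On $P$, it agrees with $\iota$ modulo $\iota(J)$.

Let $s'>0$ be rational and put $r = r(s')$. Let $Y^E_{s'}$ be the space over
$C^\flat$ attached to $E'/E$ by Definition~\ref{D:thickening}. Let $B^\flat$ be the
completed perfection of its affinoid algebra, and let $B$ be the untilt of
$B^\flat$ over $C$. The map $\gotho_{E'} \to B^{\flat\circ}$ extends to
$\gotho_{L_\infty^\flat}$, and so induces
$\beta: W(\gotho_{L_\infty^\flat}) \to B^\circ$.

The map $\beta\iota$ is the Taylor series at the point with coordinates
$(1+\delta_i)^\sharp - 1$. Every Witt component of $[1+\delta_i]-1$ is congruent to
$\delta_i$ modulo $\delta_i^2$, as one sees from the ghost components. Hence these
coordinates have valuation at least $r$, with leading terms
\begin{equation} \label{eq:additive}
\sum_{m \in I(r)} \bp^m \delta_i^{1/p^m}.
\end{equation}
By \eqref{eq:error}, $\beta\iota(J)$ has valuation at least $e+r$. So the
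restriction of $\beta\phi$ to $P$ is the Taylor series at a point whose coordinates
differ from the previous ones by terms of valuation at least $e+r-1 > r$. Therefore
$\beta\phi$ defines a $C$-algebra homomorphism
\[
\Gamma(Y_r, \calO_{Y_r}) \to B.
\]
The rings $B$, $B^\flat$, and the affinoid algebra of $Y^E_{s'}$ have the same
idempotents. Thus the induced map from points of $Y^E_{s'}$ to points of $Y_r$
carries each connected component into a single component. Moreover, if
$\sigma \in G_K$ restricts on $\gotho_{E'}$ to a point of $Y^E_{s'}$, then the image
of that point is $\theta\sigma\phi = \sigma\theta\phi$, which is the point
$\sigma|_L \in G$. In particular, the map on fibres over $0$ is the inclusion
$H \subseteq G$.

If $s'>s$, then $r>b$, so the points of $G$ lie in distinct components. Hence so do
those of $H$, and $H^{s+}=1$. In the situation of (c), take $s'$ close enough to
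$s$ that $\sigma$ defines a point of $Y^E_{s'}$. This point lies in the component
of some $g \in H$, and so $\sigma|_L = g|_L$. Then $\sigma g^{-1}$ lies in the
component of $1$, which is the graph of the Taylor series. This proves (c).

Now take $s'=s$ and pass to reductions. The reduction of $B$ is the perfection of
that of $Y^E_s$. We obtain a morphism between the two covers of
Theorem~\ref{T:AS}(c), lying over the map \eqref{eq:additive} from the perfected
affine space. So the monodromy for $E'/E$ is the pullback of the monodromy for
$L/K$, and $H^s \subseteq G^b$. The function $\sum_i \omega_i\delta_i$ pulls back to
$\sum_{i,m} \bp^m \omega_i \delta_i^{1/p^m}$, which defines the same Artin-Schreier
character as $\sum_i \omega_i^\flat \delta_i$. This proves (b).
\end{proof}

\subsection{The Galois action at a Gauss point}

\begin{hypothesis} \label{H:V}
Until the end of Section~\ref{S:connection}, let $V$ be a nonzero representation of
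$G_K$ with finite image on a finite free $\calO$-module. Assume that $G_K^{b+}$ acts
trivially, and that $G_K^b$ acts by a scalar character with refined Swan conductor
$\omega \neq 0$. Then $\omega$ is fixed by $G_K$, so $\kappa(\omega)/\kappa$ is
purely inseparable and $b \in \ZZ[1/p]$. Put $s = s(b)$, and apply
Definition~\ref{D:antecedent} to the restriction of $V$ to $G_E$. By
Proposition~\ref{P:compare}, Theorem~\ref{T:xiao} applies with the form
$\omega^\flat$.
\end{hypothesis}

\begin{defn}
Let $\tF$ be the completion of $\Frac(W(\gotho_{C^\flat}) \otimes_{\ZZ_p} \calO)$
for the multiplicative norm
\[
\Bigl| \sum_m \varpi^m [a_m] \Bigr| = \max_m \{ |\varpi|^m \rho^{v(a_m)} \}.
\]
The group $G_K$ acts on $\tF$ by $\calO$-linear isometries, and $\iota$ embeds
$F_\rho$ isometrically in $\tF$. An element $\sigma \in G_K$ acts on $F_\rho$ by the
Taylor series at $\delta_i = [\epsilon]^{c_i(\sigma)}-1$, because on $P$ the two maps
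are congruent and agree on the $x_i$. This action does not preserve $F_\rho$.

The series $\sum_m \varpi^m[a_m]$ with $a_m \in C^\flat$ which converge for $\rho$
near $1$ form a henselian discrete valuation ring with residue field $C^\flat$
\cite[\S 2]{slope}. For a fixed element $a$ of this ring and $\rho$ near $1$, we have
$|a| = \rho^{v(a_0)}$ if $a_0 \neq 0$, and $|a| \leq \rho^N$ for any given $N$ if
$a_0=0$. This ring contains $\Gamma^\dagger$ and its finite unramified extensions.
So for $h$ large, we have inclusions
\[
M \subset M_\rho \subset (V \otimes_\calO \tF)^{G_E},
\]
and a basis of $M$ over $F$ is a basis of $V \otimes_\calO \tF$ over $\tF$. We let
$G_K$ act diagonally on the latter space. Put $q = [\epsilon]^{p^h}$.
\end{defn}

\begin{lemma} \label{L:taylor}
For $h$ sufficiently large, $|q^{p^l}-1| < |\pi|$, and
\[
\tau_i^{p^l}(\bv) = \sum_{m \geq 0} \frac{(\log q^{p^l})^m}{m!}\, d_i^m(\bv)
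\qquad (\bv \in M).
\]
\end{lemma}
\begin{proof}
Take $L$ in Proposition~\ref{P:compare} to be the field cut out by $V$. We have
$v(\epsilon^{p^l}-1) = p^{l+1}e_0 > s$. So there is an element
$\sigma \in \tau_i^{p^l} G_E$ which acts trivially on $V$, and acts on $E'$ by a
Taylor series. Let $\delta$ have $i$-th coordinate $[\epsilon]^{p^l}-1$ and all other
coordinates $0$. For $h$ large, $|\delta_i| = \rho^{p^{l+1}e_0} < \rho^s$.

In the unramified extension of $\Gamma^\dagger$ with residue field $E'$, choose a lift
$\xi$ of a primitive element $\overline{\xi}$, with minimal polynomial $\Pi$. We claim
that $\sigma(\xi) = \Tay_\delta(\xi)$ for $h$ large. By Theorem~\ref{T:xiao}(a) for the
regular representation of $H$, the Taylor series of $\xi$ converges on the open
polydisc of radius $\rho^s$. It is a root of the Taylor expansion of $\Pi$, whose
coefficients have the same norms as those of $\Pi$; so it is bounded by $|\xi|$ on that
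polydisc. Given $N$, we may therefore truncate $\Tay_\delta(\xi)$ at an order
independent of $h$, with error at most $\rho^N$. If the order is large enough, the
truncation reduces modulo $\varpi$ to an element which differs from
$\sigma(\overline{\xi})$ in valuation greater than $N$. Hence
$|\Tay_\delta(\xi) - \sigma(\xi)| \leq \rho^N$ for $h$ large. Both terms are roots of
$\sigma(\Pi)$, whose distinct roots are at distances
$\rho^{v(g\overline{\xi} - \overline{\xi})}$ with $1 \neq g \in H$. Taking $N$ large
proves the claim.

Since $M_\rho \subset V \otimes F_\rho(\xi)$ is fixed by $G_E$, it follows that
$\tau_i^{p^l}$ acts on $M_\rho$ by the Taylor series at $\delta$. On $M$, this is the
Taylor series in the coordinate $X_i$ at $(1+\delta_i)^{p^h}-1 = q^{p^l}-1$. That
element has norm less than $\rho^{p^h s} = |\pi|$, and the formula follows.
\end{proof}

\section{A connection from the Galois action} \label{S:connection}

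When $l=0$, we have $\omega^\flat = \omega$, and $M^\circ/\varpi M^\circ$ is the
connection that we need. Throughout this section, we assume $l \geq 1$ and fix a
sufficiently large $h$. Lemma~\ref{L:taylor} ties $\tau_i^{p^l}$ to $d_i$; we now build a
second connection from $\tau_i$ itself.

\subsection{Almost invariant elements}

\begin{notation} \label{N:w}
Put $w = q-1$, $\lambda = \rho^{p^{h+1}e_0}$, and
\[
y_i = \frac{\tau_i - 1}{w}.
\]
We have $p^l e_0 \leq s < p^{l+1}e_0$, so
\begin{equation} \label{eq:lambda}
\lambda^{p^l} < |\pi| \leq \lambda^{p^{l-1}},
\end{equation}
with equality exactly when $b$ is critical. In particular $|p| \leq |\pi| \leq \lambda$.

For $\nu \geq 0$, put $w_\nu = q^{1/p^\nu}-1$ and
$F^{(\nu)} = F(X_1^{1/p^\nu},\dots,X_n^{1/p^\nu})$, the roots being Teichm\"uller lifts.
Since $\lambda > |\pi|^p$, the first term dominates in the Teichm\"uller expansion of
$w_\nu$. Thus $|w_\nu| = \lambda^{1/p^\nu}$, and the leading term of $w_\nu$ is
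$\bz^{p^{h+1-\nu}}$. Because $\bz \in \gr K$, we obtain:
\begin{itemize}
\item for $\nu \geq 1$, $w_\nu$ has the same leading term as an element of $F^{(\nu-1)}$;
\item $w$ has the same leading term as the $p$-th power of an element of $F$.
\end{itemize}
Let $\gothm$ be the ideal $(p,w)$ of $\ZZ_p\llbracket w \rrbracket$; its elements have norm
at most $\lambda$. The cyclotomic character of $G_K$ is trivial modulo $p$, so
$\sigma(w)/w \in 1+\gothm$ for all $\sigma \in G_K$. For $f \in F$, the Taylor formula gives
\begin{equation} \label{eq:on F}
|(\sigma-1)f| \leq \lambda|f|, \qquad |y_i f - d_i f| \leq \lambda |f|.
\end{equation}

Let $F^{(\infty)}$ be the closure of the union of the $F^{(\nu)}$. It is also the closure of
$\Frac(W(\gotho_{K_\infty^\flat}) \otimes \calO)$. The monomials $X^m$, for
$m \in (\ZZ[1/p] \cap [0,1))^n$, form an orthogonal basis of $F^{(\infty)}$ over $F$. Write
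$p^{\nu(m)}$ for the least common denominator of $m_1,\dots,m_n$.
\end{notation}

\begin{lemma} \label{L:orthogonal}
Let $f = \sum_{m \neq 0} f_m X^m \in F^{(\infty)}$, and put
\[
\|f\| = \max_{m \neq 0} \{ |f_m X^m|\, |w_{\nu(m)}| \}.
\]
Then $|f| \leq \lambda^{-1/p}\|f\|$, and
$\max_i |(\tau_i-1)f| = \max_i \dist((\tau_i-1)f, F) = \|f\|$.
\end{lemma}
\begin{proof}
The first inequality is clear. We have $\tau_i(X^m) = q^{m_i}X^m$. By \eqref{eq:on F}, up to
an error of norm less than $\|f\|$, the element $(\tau_i-1)f$ equals
\[
\sum_{\nu \geq 1} w_\nu \sum_{\nu(m) = \nu} (p^\nu m_i) f_m X^m.
\]
With an error of the same kind, we may replace each $w_\nu$ by an element of $F^{(\nu-1)}$.
The $F$-span of the $X^m$ with $\nu(m)=\nu$ is stable under multiplication by $F^{(\nu-1)}$.
So after this replacement, the terms for different $\nu$ are orthogonal to each other and to
$F$. For each $m$, some $p^{\nu(m)}m_i$ is prime to $p$, and the result follows.
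\end{proof}

\begin{lemma} \label{L:ax}
Let $a \in \tF$.
\begin{enumerate}
\item[(a)] If $|(g-1)a| \leq \eta$ for all $g \in G_E$, then $\dist(a, F^{(\infty)}) \leq \eta$.
\item[(b)] If $|a| \leq A$ and $|(\sigma-1)a| \leq A\lambda$ for all $\sigma \in G_K$, then
$\dist(a,F) \leq A\lambda^{1-1/p}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is Tate's averaging argument \cite{tate}. By density, we may assume that $a$ lies in
$\Frac(W(\gotho_{E''}) \otimes \calO)$ for some finite Galois extension $E''$ of
$K_\infty^\flat$. Since $K_\infty^\flat$ is perfect, $E''$ contains elements $u$ of trace $1$
with valuation arbitrarily close to $0$. The trace of $[u]$ is then a $1$-unit. Dividing by it
gives elements $u'$ of trace $1$ with norm arbitrarily close to $1$. The trace of $u'a$ lies in
$F^{(\infty)}$, and is within $|u'|\eta$ of $a$.

For (b), take $A'>A$. By (a), $a$ is within $A'\lambda$ of an element $f_0 + f$, where
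$f_0 \in F$ and $f$ is as in Lemma~\ref{L:orthogonal}. Then $|f_0| \leq A'$, so
\eqref{eq:on F} gives $|(\tau_i-1)f| \leq A'\lambda$. Hence $\|f\| \leq A'\lambda$ and
$|f| \leq A'\lambda^{1-1/p}$.
\end{proof}

\begin{lemma} \label{L:derivative}
Let $R$ be a $\ZZ_p\llbracket w \rrbracket$-subalgebra of $\gotho_{\tF}$. Suppose that
$(\sigma-1)R \subseteq wR$ for all $\sigma \in G_K$, and that $(g-1)R \subseteq w\gothm R$ for
all $g \in G_E$ fixing $\mu_{2p}$. Then each $a \in R$ has reduction
$\overline{a} \in \kappa^{p^h}$, and $\overline{y_i a} = d_i \overline{a}$.
\end{lemma}
\begin{proof}
The first assertion follows from Lemma~\ref{L:ax}(b). For the second, we begin by finding
$a' \in \tF$ with
\begin{equation} \label{eq:corrected}
|a'-a|<1, \qquad |y_i(a'-a)|<1 \quad (i=1,\dots,n), \qquad
\sup_{g \in G_E} |(g-1)a'| < \lambda.
\end{equation}
If $G_E$ fixes $\mu_{2p}$, take $a'=a$.

Otherwise $p=2$; choose $g_0 \in G_E$ not fixing $\mu_4$. Let $w'$ be a square in $F$ with the
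same leading term as $w$, and put $u = 1 - w'/w$, so that $|u|<1$. As $w'$ is a square,
$|(\tau_i-1)u| \leq \lambda^2$. For $g \in G_E$,
\[
(g-1)u = \frac{w'}{w}\Bigl(1 - \frac{w}{g(w)}\Bigr).
\]
Modulo $\gothm^2$, the last factor is $0$ if $g$ fixes $\mu_4$, and is $2+w$ otherwise. Also
$|2+w| = \lambda$, since $2$ and $w$ have different leading terms. Hence
$|(g_0-1)u| = \lambda$. Every $\sigma \in G_K$ moves both $(g_0-1)u$ and $(g_0-1)a \in wR$ by
at most $\lambda^2$. So the ratio $a_1 = (g_0-1)a/(g_0-1)u$ satisfies $|a_1| \leq 1$ and
$|(\sigma-1)a_1| \leq \lambda$. Put $a' = a - a_1u$. By the product rule,
$|y_i(a_1u)| \leq \max\{\lambda,|u|\}$, and
$|(g-1)a'| \leq \lambda \max\{\lambda,|u|\}$ both for $g=g_0$ and for $g$ fixing $\mu_4$. This
gives \eqref{eq:corrected}.

By Lemma~\ref{L:ax}(a), we can now choose $f_0 \in \gotho_F$, and $f$ as in
Lemma~\ref{L:orthogonal}, with $|a' - f_0 - f| < \lambda$. Then $y_i f$ is congruent to
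$y_i a - d_i f_0$ modulo the maximal ideal of $\gotho_{\tF}$. Since $y_i a \in R$, its
reduction lies in $\kappa^{p^h}$. As $w$ has the leading term of an element of $F$, we deduce
that $\dist((\tau_i-1)f, F) < \lambda$ for all $i$. By Lemma~\ref{L:orthogonal},
$\|f\| < \lambda$, so $|f|<1$ and $|y_i f|<1$. Thus $\overline{a} = \overline{f_0}$ and
$\overline{y_i a} = d_i \overline{f_0}$.
\end{proof}

\subsection{Reduction of the difference operators}

Let $\gotho_w$ be the valuation ring of the closure of $\QQ_p(w)$ in $\tF$. The operators $y_i$
are $\gotho_w$-linear. They commute on the vectors fixed by the Galois group of
$K_\infty(\mu_{p^\infty})$, and all vectors below are of this kind.

\begin{lemma} \label{L:bounded}
For $\bv \in M$, the vectors $y^I \bv$, for $I \in \ZZ_{\geq 0}^n$, form a bounded set. The series
\[
D(Y) = \frac{\log(1+wY)}{\log(1+w)}
\]
belongs to the Tate algebra $\gotho_w\langle Y \rangle$, and $D(y_i)\bv = d_i \bv$. Its reduction is
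\[
\overline{D}(Y) = Y^{p^{l-1}} + \frac{(Y^p-Y)^{p^{l-1}}}{1+c},
\qquad
c = \begin{cases} \bp^{-p^{h+l}} & \text{if $b$ is critical,} \\ 0 & \text{otherwise.} \end{cases}
\]
\end{lemma}
\begin{proof}
Consider the monic polynomial $B(Y) = w^{-p^l}((1+wY)^{p^l}-1)$. For $0<m<p^l$, the coefficient of
$Y^m$ has norm $|p|^{l-v_p(m)}\lambda^{m-p^l}$. By \eqref{eq:lambda},
$|p| \leq \lambda^{p^l-p^{l-1}}$. So this norm is less than $1$, unless $b$ is critical and
$m = p^{l-1}$. In that case the coefficient has the same reduction as
$-(\pi/w^{p^{l-1}})^{p-1}$. By the choice of $\gamma$, the element $\pi/w^{p^{l-1}}$ reduces to
$\bz^{-p^{h+l}}$. Since $\bz^{p-1} = -\bp$, in all cases
\[
B \in \gotho_w[Y], \qquad \overline{B} = Y^{p^l} + cY^{p^{l-1}}.
\]

By Lemma~\ref{L:taylor}, $B(y_i) = w^{-p^l}(\tau_i^{p^l}-1)$ acts on $M$ as a series in $d_i$ whose
coefficients lie in $\gotho_w$ and tend to $0$. Since the $d_i$ preserve $M^\circ$, the monomials in
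the $B(y_i)$ carry $\bv$ into a bounded set. The ring $\gotho_w[Y]$ is finite over $\gotho_w[B]$, so
the $y^I\bv$ are bounded as well.

Finally,
\[
D(Y) = \frac{\log(1+w^{p^l}B(Y))}{\log(1+w^{p^l}B(1))}.
\]
Since $|w^{p^l}|<|\pi|$ and $1+c \neq 0$, this lies in $\gotho_w\langle Y \rangle$ and reduces to
$\overline{B}(Y)/(1+c)$. Taking the logarithm of the formula of Lemma~\ref{L:taylor} gives
$D(y_i)\bv = d_i\bv$.
\end{proof}

\begin{prop} \label{P:connection}
There exist a basis $\be_1,\dots,\be_d$ of $V \otimes \tF$, consisting of vectors of the form
$y^I\bv$ with $\bv \in M$, and a connection $N = ((\kappa^{p^h})^d, \nabla_i)$ for the derivations
$d_i$, with the following property. For all $I$ and $m$, the coordinates of $y^I\be_m$ lie in
$\gotho_{\tF}$, and their reduction is $\nabla^I$ applied to the $m$-th standard basis vector.
\end{prop}
\begin{proof}
Fix a basis $\bv_1,\dots,\bv_d$ of $M$. Let $S$ be the $\gothm$-adic completion of
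$\ZZ_p\llbracket w \rrbracket[y_1,\dots,y_n]$. By Lemma~\ref{L:bounded}, we may form the bounded
module $\calM = \sum_m S\bv_m$. An element $g \in G_E$ with cyclotomic character $u$ fixes the
$\bv_m$, and acts on $S$ by
\[
w \mapsto (1+w)^u-1, \qquad y_i \mapsto \frac{(1+wy_i)^u-1}{(1+w)^u-1}.
\]
This is the identity modulo $w$. If $u \equiv 1 \pmod{2p}$, then $p$ divides $\binom{u}{2}$, and it
is the identity modulo $w\gothm$. Also $\tau_i = 1+wy_i$. Hence
\begin{equation} \label{eq:stable}
(\sigma-1)\calM \subseteq w\calM \quad (\sigma \in G_K), \qquad
(g-1)\calM \subseteq w\gothm\calM \quad (g \in G_E \text{ fixing } \mu_{2p}).
\end{equation}

Choose $A>1$ with $A|\varpi|<1$ and $A^2\lambda^{1-1/p}<1$. Among the $y^I\bv_m$, choose
$\be_1,\dots,\be_d$ whose determinant has norm within a factor $A$ of the supremum. By Cramer's rule,
all vectors of $\calM$ have coordinates of norm at most $A$ in this basis. Let $U_\sigma$ be the
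matrix of $\sigma$. By \eqref{eq:stable}, the columns of $(U_\sigma-1)/w$ are coordinate vectors of
elements of $\calM$. If $a$ is the coordinate vector of $\bv \in \calM$, and $a'$ is that of
$(\sigma-1)\bv$, then
\begin{equation} \label{eq:coordinates}
\sigma(a) - a = U_\sigma^{-1}\bigl(a' - (U_\sigma-1)a\bigr).
\end{equation}
This has norm at most $A^2\lambda$. By Lemma~\ref{L:ax}(b), the entries of $a$ are at distance less
than $1$ from $F$. As $|F^*|$ does not meet $(1,A]$, they lie in $\gotho_{\tF}$.

Let $R_0$ be the $\ZZ_p\llbracket w \rrbracket$-algebra generated by all such entries, and let $R$ be
its localization at $1+wR_0$. By \eqref{eq:stable} and \eqref{eq:coordinates}, $R$ satisfies the
hypotheses of Lemma~\ref{L:derivative}. Put $N_i = (U_{\tau_i}-1)/w$. The coordinate vector of
$y_i\bv$ is $N_i\tau_i(a) + y_i a$, which by that lemma reduces to
$(\overline{N_i} + d_i)\overline{a}$. So we set $\nabla_i = d_i + \overline{N_i}$. The commutator of
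any two of these operators is linear, and it kills the standard basis because the $y_i$ commute.
Hence the $\nabla_i$ commute.
\end{proof}

\subsection{The $p$-curvature}

\begin{prop} \label{P:curvature}
View $N$ as a connection over $\kappa$, by means of the isomorphism $\kappa \cong \kappa^{p^h}$
given by $a \mapsto a^{p^h}$. Then every root of $N$ has the form
\[
\bigl(f_b\,\omega_i + m_i(\bz^{-1} - \bz^{-p})\bigr)_i \qquad (m_i \in \FF_p).
\]
\end{prop}
\begin{proof}
We work over $\kappa^{p^h}$. Fix $i$, and put $\vartheta = (\omega_i^\flat)^{p^{h+1}}$. We first show
that $\vartheta$ is the only eigenvalue of
$\overline{D}(\nabla_i)^p - \overline{D}(\nabla_i)$.

By Theorem~\ref{T:xiao}(b), for $a$ large the operator $(d_i^p-d_i)^{p^a}$ acts on
$M^\circ/\varpi M^\circ$ as the scalar $\vartheta^{p^a}$. Increasing $a$, we may lift this scalar to a
$p^2$-th power $f \in \gotho_F$. Put $\Theta_m(Y) = (Y^p-Y)^{p^{a+m}}$. Multiplication by $f^{p^m}$
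commutes with $d_i$ modulo $p^{m+2}$. By induction on $m$ and the binomial theorem,
\[
\Theta_m(d_i) \equiv f^{p^m} \pmod{\varpi^{m+1}} \quad \text{on } M^\circ.
\]
By Lemma~\ref{L:bounded}, it follows that $\Theta_m(D(y_i))\bv - f^{p^m}\bv \to 0$ as $m \to \infty$,
for each $\bv \in M$. Apply a fixed monomial $y^I$. It commutes with $D(y_i)$. It also commutes with
$f^{p^m}$ in the limit, because $\sigma(f^{p^m}) - f^{p^m} \to 0$ for every $\sigma \in G_K$. So the
same convergence holds for the vectors $\be_1,\dots,\be_d$. Now reduce, using
Proposition~\ref{P:connection} and the fact that $c$, being a $p$-th power, commutes with $\nabla_i$.
We find that for $m$ large, $\Theta_m(\overline{D}(\nabla_i))$ acts on the standard basis as
$\vartheta^{p^{a+m}}$.

Put $\Phi = \Psi_i^{p^{l-1}}/(1+c)$. The formula for $\overline{D}$ gives
\[
\overline{D}(\nabla_i)^p - \overline{D}(\nabla_i) = \Psi_i^{p^{l-1}} + \Phi^p - \Phi = \Phi^p + c\Phi.
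\]
This operator is linear, so by the previous paragraph its only eigenvalue is $\vartheta$.

If $b$ is not critical, then $c=0$ and $\vartheta = (\bp^l\omega_i)^{p^{h+l+1}}$. So the only
eigenvalue of $\Psi_i$ is $(f_b\,\omega_i)^{p^{h+1}}$. If $b$ is critical, then
\[
\vartheta = (\bp^l\omega_i)^{p^{h+l+1}} + (\bp^{l-1}\omega_i)^{p^{h+l}}.
\]
The solutions of $Y^p + cY = \vartheta$ are then $(\bp^l\omega_i + m_i\bz^{-1})^{p^{h+l}}$ for
$m_i \in \FF_p$. Multiply by $1+c = (1+\bp^{-1})^{p^{h+l}}$, and use $\bp^{-1}\bz^{-1} = -\bz^{-p}$.
This shows that each eigenvalue of $\Psi_i$ has the form
$(f_b\,\omega_i + m_i(\bz^{-1}-\bz^{-p}))^{p^{h+1}}$.
\end{proof}

\section{The Hasse-Arf theorem for refined conductors}

We now drop Hypotheses~\ref{H:mixed} and~\ref{H:V}, and allow $K$ to have either characteristic.

\subsection{Divisibility of multiplicities}

\begin{defn}
Let $V$ be a representation of $G_K$ with finite image over an algebraically closed field of
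characteristic $0$, in which we identify $\mu_p$ with $\FF_p$. Let $\omega = \rsw(\chi)$ be a nonzero
form of level $b>0$. The \emph{multiplicity} of $\omega$ in $V$ is the dimension of the subspace on
which $G_K^b$ acts by $\chi$.
\end{defn}

\begin{theorem} \label{T:main}
Let $K$ be a complete discretely valued field whose residue field has characteristic $p>0$ and a
finite $p$-basis. The multiplicity of a nonzero refined Swan conductor $\omega$ of level $b$, in any
representation of $G_K$ with finite image, is divisible by
\[
[\kappa(\omega):\kappa]_{\ins} \cdot \ind(f_b\,\alpha_\omega).
\]
\end{theorem}
\begin{proof}
The group $G_K$ acts on the normal extension $\Frac \gr C$ of $\kappa$ through its tame quotient, which
is the full automorphism group. So the stabilizer of $\omega$ corresponds to a finite tame extension
$K'$, for which $\Frac \gr K'$ is the separable closure of $\kappa$ in $\kappa(\omega)$. Replace $K$ by
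$K'$, and replace $V$ by the subspace on which $G_K^b$ acts by $\chi$. This changes neither
$\kappa(\omega)$ nor $f_b\,\alpha_\omega$, and $\kappa(\omega)/\kappa$ is now purely inseparable.

A further extension of $K$ of degree prime to $p$ changes neither $[\kappa(\omega):\kappa]$ nor the
index. Passing to a Sylow subgroup, we may thus assume that $G_K$ acts through a $p$-group. Then $V$ is
defined over some $\ZZ_p[\zeta_{p^m}]$. In mixed characteristic, we may likewise arrange
Hypothesis~\ref{H:mixed}.

By Lemma~\ref{L:azumaya}, it suffices to find a connection over $\kappa$ of dimension $\dim V$, all of
whose roots have the form $(f_b\,\omega_i + c_i^p - c_i)_i$ with $c_i \in \kappa$. In equal
characteristic, Theorem~\ref{T:xiao} shows that $M^\circ/\varpi M^\circ$ is such a connection, once
$\kappa^{p^h}$ is identified with $\kappa$. The same holds in mixed characteristic when $l=0$, by
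Proposition~\ref{P:compare}. When $l \geq 1$, use Proposition~\ref{P:curvature}.
\end{proof}

\begin{cor} \label{C:rank}
Let the residue field $k$ be arbitrary, and let $2r$ be the rank of the alternating form
$d(\bp^j\alpha_\omega) \in \Omega^2_{\kappa(\omega)}$. Then the multiplicity of $\omega$ in any
representation with finite image is divisible by $p^r\,[\kappa(\omega):\kappa]_{\ins}$.
\end{cor}
\begin{proof}
Put $Z = \kappa(\omega)$. Suppose first that $k$ has a finite $p$-basis. Let $Z'/Z$ be a splitting field
for $f_b\,\alpha_\omega$ whose degree equals the index. Over $Z'$, we have
$f_b\,\alpha_\omega = \beta - \calC(\beta)$ with $\beta$ closed. Complete $Z'$ at an extension of the
$t$-adic valuation to obtain a field $k'((t'))$, and expand forms into homogeneous terms, with $\dlog t'$
in degree $0$. The operator $d$ preserves degrees, while $\calC$ divides them by $p$. The form
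$f_b\,\alpha_\omega$ has no terms of degree below that of $\bp^j\omega$, which is negative. Hence
neither has $\beta$, and the two forms agree in that degree. So $\bp^j\alpha_\omega$ becomes closed over
the fraction field $Z'' = k'(t')$ of the graded ring of $Z'$, which is an extension of $Z$.

A $2$-form of rank $2r$ can vanish over $Z''$ only if the kernel of
$\Omega^1_Z \otimes_Z Z'' \to \Omega^1_{Z''}$ has dimension at least $r$. That kernel has the same
dimension as $\Omega^1_{Z''/Z}$, so $p^r$ divides $[Z'':Z]$. Now $Z$ is a rational function field in one
homogeneous variable, so its $t$-adic valuation is defectless. Thus the degrees $[Z'':Z]$, for the
various extensions of the valuation, sum to $[Z':Z]$. Hence $p^r$ divides the index, and
Theorem~\ref{T:main} applies.

For general $k$, lift a $p$-basis, and choose a finite subset $\Sigma$ of it. Adjoin to $K$ all $p$-power
roots of the elements $u \notin \Sigma$, and complete. For $\Sigma$ large, the refined conductors of $V$
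involve no $du$ with $u \notin \Sigma$, so their multiplicities are unchanged. Also $Z$ lies in the
extension of $\kappa^{\sep}$ generated by $p$-power roots of $t$ and of $\Sigma$. So the
$u \notin \Sigma$ remain $p$-independent in $Z$, and the inseparable degree is unchanged. The kernel of
the induced map on $\Omega^1_Z$ is spanned by the $du$ with $u \notin \Sigma$, and shrinks to $0$ as
$\Sigma$ grows. So $r$ is also unchanged for $\Sigma$ large, and we are reduced to the first case.
\end{proof}

\begin{remark}
The conjugates of $\omega$ all have the same multiplicity. Together they therefore account for a subspace
of $V$ whose dimension is divisible by $[\kappa(\omega):\kappa]$. This degree is the product of the
denominator of $b$ and the degree of an extension of $k$. Divisibility by the first factor already gives
the integrality of the Swan conductor.
\end{remark}

\subsection{Sharpness}

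\begin{example} \label{E:sharp}
Fix $m_1, m_2 \geq 0$ with $m = m_1+m_2>0$, and fix $N \geq 2$. Let $K$ be of mixed characteristic and
contain $\mu_{p^N}$. Suppose that the lifted $p$-basis includes $u_1,\dots,u_m,u'_1,\dots,u'_m$. Adjoin
elements $\xi_i$ with
\[
\xi_i^p = u_i \quad (i \leq m_1), \qquad \xi_i^p + t\xi_i = u_i \quad (i > m_1),
\]
to obtain an extension $K'$ of degree $p^m$. Put
\[
a = 1 + pt\sum_{i \leq m_1} u'_i\xi_i + t^2\sum_{i > m_1} u'_i\xi_i.
\]
Let $V$ be induced from the Kummer character of $G_{K'}$ attached to $a^{1/p^N}$, and put
$b = Ne+e_0-1$.

To compute the conductor, let $L$ be the Galois closure of $K'(a^{1/p^N})$, and lift the $\xi_i$ and
$a^{1/p^N}$ to $Q$. Take $r \geq b$. By \eqref{eq:error}, the lifts satisfy the Taylor expansions of the
defining equations on $Y_r$, up to valuation $e+r$. Since $r > pe_0$, on the component of $1$ the function
$\xi_i$ varies to leading order by $u_i\delta_i/(p\xi_i^{p-1})$ for $i \leq m_1$, and by $u_i\delta_i/t$
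for $i>m_1$. So $a$ varies by
\[
t\sum_{i \leq m_1} u'_i\xi_i\delta_i + t\sum_{i>m_1} u'_iu_i\delta_i,
\]
plus terms of valuation greater than $r+1$. Write the lift of $a^{1/p^N}$ as $a^{1/p^N}(1+(\zeta-1)\eta)$.
If $r>b$, then $\eta$ reduces to $0$. If $r=b$, then $\bp^{N-1}\bz^p(\overline{\eta}^p-\overline{\eta})$ is
the leading term of the variation above. The same computation applies to all conjugates. By
Theorem~\ref{T:AS}, the only refined conductor of $V$ is, up to sign,
\[
\omega = \frac{t}{\bp^{N-1}\bz^p}\Bigl( \sum_{i \leq m_1} u'_i u_i^{1/p}\dlog u_i
+ \sum_{i>m_1} u'_i\,du_i \Bigr).
\]
Here $[\kappa(\omega):\kappa] = p^{m_1}$. The elements $\bp$ and $\bz$ are $p$-th powers in $\kappa$, so
$d(\bp^j\alpha_\omega)$ has rank $2m_2$. As $\dim V = p^{m_1+m_2}$, the multiplicity of $\omega$ equals the
divisor given by Theorem~\ref{T:main}, and also that given by Corollary~\ref{C:rank}. On the other hand, the
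$p$-th symmetric power of $\omega$ is defined over $\kappa$. Rationality of the product of the refined
conductors would thus account for at most one factor of $p$.
\end{example}

\subsection{Comments on the converse} \label{S:converse}

For a fixed field $K$ of mixed characteristic, the divisor in Theorem~\ref{T:main} need not itself occur as
a multiplicity. Suppose that $k$ is imperfect and that $p$ does not divide $e$. Let $b$ be an integer with
$e+e_0 < b < 2e+e_0$, so that $f_b = \bp$. Choose $g \in \gr K$ homogeneous of degree $e-b$ with
$dg \wedge d\bp \neq 0$, and put $\omega = \bp^{-1}dg$. Both factors in Theorem~\ref{T:main} equal $1$.
However, $\omega$ is not closed, whereas the refined Swan conductor of a character of $G_K$ is closed
\cite[\S 2]{bright-newton}. So $\omega$ never has multiplicity $1$. We leave the following open.

\begin{question}
For $K$ of mixed characteristic, what is the greatest common divisor of the multiplicities of a given form
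$\omega$? How does it depend on the extension $K(\mu_{p^\infty})/K$?
\end{question}

\begin{thebibliography}{99}

\bibitem{as1}
A. Abbes and T. Saito, Ramification of local fields with imperfect residue fields,
\textit{Amer. J. Math.} \textbf{124} (2002), 879--920.

\bibitem{as2}
A. Abbes and T. Saito, Ramification of local fields with imperfect residue fields II,
\textit{Doc. Math.}, Extra Volume Kato (2003).

\bibitem{bmr}
R. Bezrukavnikov, I. Mirkovi\'c, and D. Rumynin, Localization of modules for a semisimple Lie algebra in
prime characteristic, \textit{Ann. of Math.} \textbf{167} (2008), 945--991.

\bibitem{bms}
B. Bhatt, M. Morrow, and P. Scholze, Integral $p$-adic Hodge theory,
\textit{Publ. Math. IH\'ES} \textbf{128} (2018), 219--397.

\bibitem{bright-newton}
M. Bright and R. Newton, Evaluating the wild Brauer group,
\textit{Invent. Math.} \textbf{234} (2023), 819--891.

\bibitem{caruso}
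X. Caruso, Repr\'esentations galoisiennes $p$-adiques et $(\varphi,\tau)$-modules,
\textit{Duke Math. J.} \textbf{162} (2013), 2525--2607.

\bibitem{gs}
P. Gille and T. Szamuely, \textit{Central Simple Algebras and Galois Cohomology},
Cambridge Univ. Press, 2006.

\bibitem{hattori}
S. Hattori, Ramification theory and perfectoid spaces,
\textit{Compos. Math.} \textbf{150} (2014), 798--834.

\bibitem{hu}
H. Hu, Ramification and nearby cycles for $\ell$-adic sheaves on relative curves,
\textit{Tohoku Math. J.} \textbf{67} (2015), 153--194.

\bibitem{kato-diff}
K. Kato, Swan conductors with differential values,
\textit{Adv. Stud. Pure Math.} \textbf{12} (1987), 315--342.

\bibitem{kato}
K. Kato, Swan conductors for characters of degree one in the imperfect residue field case,
\textit{Contemp. Math.} \textbf{83} (1989), 101--131.

\bibitem{kato-saito}
K. Kato and T. Saito, Coincidence of two Swan conductors of abelian characters,
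\textit{\'Epijournal G\'eom. Alg\'ebrique} \textbf{3} (2019), Article 15.

\bibitem{slope}
K. S. Kedlaya, Slope filtrations revisited, \textit{Doc. Math.} \textbf{10} (2005), 447--525.

\bibitem{kedlaya}
K. S. Kedlaya, Swan conductors for $p$-adic differential modules, I: A local construction,
\textit{Algebra Number Theory} \textbf{1} (2007), 269--300.

\bibitem{leborgne}
J. Le Borgne, Optimisation du th\'eor\`eme d'Ax-Sen-Tate et application \`a un calcul de cohomologie
galoisienne $p$-adique, \textit{Ann. Inst. Fourier} \textbf{60} (2010), 1105--1123.

\bibitem{ooe}
R. Ooe, F-characteristic cycle of a rank $1$ sheaf on an arithmetic surface,
\textit{\'Epijournal G\'eom. Alg\'ebrique} \textbf{9} (2025), Article 20.

\bibitem{saito-wild}
T. Saito, Wild ramification and the characteristic cycle of an $\ell$-adic sheaf,
\textit{J. Inst. Math. Jussieu} \textbf{8} (2009), 769--829.

\bibitem{saito3}
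T. Saito, Ramification of local fields with imperfect residue fields III,
\textit{Math. Ann.} \textbf{352} (2012), 567--580.

\bibitem{saito-cc}
T. Saito, The characteristic cycle and the singular support of a constructible sheaf,
\textit{Invent. Math.} \textbf{207} (2017), 597--695.

\bibitem{saito-graded}
T. Saito, Graded quotients of ramification groups of local fields with imperfect residue fields,
\textit{Amer. J. Math.} \textbf{145} (2023); arXiv:2004.03768.

\bibitem{scholze}
P. Scholze, Perfectoid spaces, \textit{Publ. Math. IH\'ES} \textbf{116} (2012), 245--313.

\bibitem{tate}
J. Tate, $p$-divisible groups, in \textit{Proceedings of a Conference on Local Fields},
Springer, 1967, 158--183.

\bibitem{xiao1}
L. Xiao, On ramification filtrations and $p$-adic differential modules, I: the equal characteristic case,
\textit{Algebra Number Theory} \textbf{4} (2010), 969--1027.

\bibitem{xiao2}
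L. Xiao, On ramification filtrations and $p$-adic differential equations, II: mixed characteristic case,
\textit{Compos. Math.} \textbf{148} (2012), 415--463.

\bibitem{xiao-refined}
L. Xiao, On the refined ramification filtrations in the equal characteristic case,
\textit{Algebra Number Theory} \textbf{6} (2012), 1579--1667.

\end{thebibliography}

\end{document}
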